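\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}\newcommand{\BD}{\mathbb{D}}
\newcommand{\BP}{\mathbb{P}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}\newcommand{\fkq}{\mathfrak{q}}
\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\hCh}{\wh{\mathrm{Ch}}{}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}[subsubsection]{Theorem}
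\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Heights of arithmetic diagonal cycles]{Heights of arithmetic diagonal cycles: non-vanishing and the Hodge index sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We fix a tempered automorphic representation occurring in a compact orthogonal or unitary Shimura variety of odd dimension $n\geq3$ and squarefree level. We determine the asymptotic behaviour of the Beilinson--Bloch heights of its Gan--Gross--Prasad cycles as the special divisor varies, subject to local conditions. The heights are non-zero and have the sign predicted by the arithmetic Hodge index conjecture. When the Shimura variety has everywhere good reduction, they are unconditionally defined, and the pairing is definite on spaces of diagonal cycles of unbounded dimension.
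\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Shimura variety attached to an orthogonal group of signature $(n,2)$ or a unitary group of signature $(n,1)$, and let $\iota\colon Y\to X$ be a special divisor. The graph $\Delta_Y$ of $\iota$ is a cycle of codimension $n$ on the $(2n-1)$-fold $X\times Y$, the \emph{arithmetic diagonal cycle}. The arithmetic Gan--Gross--Prasad (GGP) conjecture \cite[\S27]{GGP}, \cite{RSZ} relates the Beilinson--Bloch heights of its Hecke components to central derivatives of Rankin--Selberg $L$-functions. For $n=1$ it is the Gross--Zagier formula. In the unitary case, the local steps towards it are the arithmetic fundamental lemma \cite{Z21} and the arithmetic transfer conjectures, which Luo, Rapoport and Zhang \cite{LRZ} have recently extended at ramified places.

A formula of this kind does not by itself say whether the heights are ever non-zero, or what their sign is. For $n=1$ the sign comes from the positivity of the N\'eron--Tate height, and the heights of Heegner points are known to grow, cf.\ \cite{NS,RT}. In higher codimension the corresponding positivity is the arithmetic Hodge index conjecture \cite{Be}, which is open. It is not even known that a non-torsion cycle has non-zero pairing with some other cycle.

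In this paper we prove non-vanishing and determine the sign for odd $n$, when the representation on $X$ is fixed and $Y$ varies. We make no comparison with $L$-functions. For this reason the method applies to orthogonal groups as well as to unitary groups.

\subsection{The main result}
We refer to \S\ref{s:setting} for the precise definitions. Let $n\geq3$ be odd and let $X$ be compact, of squarefree level $N$. Here $N$ is the finite set of places of bad reduction. Let $\pi$ be an automorphic representation which occurs in the cohomology of $X$ and is tempered above two good primes $p_1,p_2$. Let $t$ be a Hecke operator which projects the cohomology of $X$ onto the part $M$ belonging to $\pi$ and $\ov\pi$.

We let $Y$ run through the \emph{admissible} special divisors. They have squarefree discriminant and prescribed behaviour at finitely many places. The Hecke algebra of $Y$ at $p_1p_2$ does not depend on $Y$. It contains a non-zero ideal $\CI$ which kills the non-generic part of the cohomology. For $\varphi\in\CI$ we obtain a cohomologically trivial cycle
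\[
\gamma_Y(\varphi)=(t\times\varphi)\,\Delta_Y\in\Ch^n(X\times Y)_\BR .
\]
Let $\deg Y$ and $\hgt Y$ be the degree and the Faltings height of $Y$ with respect to the Hodge bundle. Let $\omega_\pi$ be the spherical function of $\pi$ at $p_1p_2$, and set
\begin{equation}\label{eq:alpha}
\alpha_\pi(\varphi)=\int(\varphi^\vee*\varphi)(g)\,\omega_\pi(g)\,dg,\qquad \varphi^\vee(g)=\varphi(g^{-1}).
\end{equation}
The integral is taken over the smaller group.

\begin{theorem}\label{thm:main}
Let $\varphi\in\CI$ be non-zero. Then $\alpha_\pi(\varphi)>0$. As $Y$ runs through the admissible special divisors, $\hgt Y/\deg Y$ tends to $+\infty$, and
\begin{equation}\label{eq:main}
\big\langle\gamma_Y(\varphi),\gamma_Y(\varphi)\big\rangle
=-\Big(\frac{\dim M}{\deg X}\,\alpha_\pi(\varphi)+o(1)\Big)\hgt Y
\end{equation}
whenever the Beilinson--Bloch height on the left is defined. If $N=\emptyset$, it is defined for all $Y$ and all $\varphi$.
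\end{theorem}

The Hodge index conjecture predicts the sign $(-1)^n=-1$. The next statement is unconditional.

\begin{corollary}\label{cor:main}
Let $\CI_0\subset\CI$ be a subspace of finite dimension. For all but finitely many admissible $Y$, the map $\gamma_Y\colon\CI_0\to\Ch^n(X\times Y)_\BR$ is injective and, if $N=\emptyset$, the height pairing is negative definite on its image.
\end{corollary}

\begin{remark}
One expects that a Hecke operator which kills the cohomology acts trivially modulo the kernel of the height pairing. Granting this, the left side of \eqref{eq:main} is $\sum_\sigma|\wh\varphi(\sigma)|^2\langle\Delta_{\pi,\sigma},\Delta_{\pi,\sigma}\rangle$, where $\sigma$ runs through the generic eigensystems on $Y$. The theorem then says that the number of $\sigma$ with $\langle\Delta_{\pi,\sigma},\Delta_{\pi,\sigma}\rangle<0$ tends to infinity. It also says that the Satake parameters of the $\sigma$, weighted by heights, are distributed according to the Plancherel measure times the local Ichino--Ikeda integral, cf.\ Lemma \ref{lem:alpha}. We do not use this interpretation.
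\end{remark}

\subsection{Summary of cases}
Let $F_0\neq\BQ$ be the totally real base field.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Case & Groups & Discriminant of $Y$ & $N=\emptyset$ occurs for\\
\hline
(O) & $\SO(n-1,2)\subset\SO(n,2)$ & squarefree & $n\equiv1,3\ (8)$, $[F_0:\BQ]$ odd\\
\hline
(U) & $\U(n-1,1)\subset\U(n,1)$ & squarefree, inert & $n\equiv1\ (4)$, $[F_0:\BQ]$ odd\\
\hline
\end{tabular}
\end{center}
\medskip

Every odd $n$ occurs with $\#N\leq1$. In case (O) there are always infinitely many admissible $Y$. In case (U) we must exclude from the discriminant the places which are supersingular for $\pi$. There are then infinitely many admissible $Y$ as soon as infinitely many inert places remain.

Two limitations should be stated. We do not prove the arithmetic GGP conjecture or the transfer conjectures of \cite{LRZ}. When $N\neq\emptyset$, we do not prove the conjecture of Beilinson and Bloch that the height is always defined; Remark \ref{rem:flat} gives a sufficient condition.

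\subsection{The method}
As in \cite{LRZ}, we make the ambient space regular by arranging that at each prime one factor is smooth and the other is regular. In case (U) with $[F_0:\BQ]$ odd, the CM extension is necessarily ramified at some finite place, and there we rely on the exotic smooth models.

The cycle $\Delta_Y$ is the pull-back of the diagonal of $X\times X$. Hence its arithmetic self-intersection is the pairing of the divisor $Y$ with an arithmetic class which does not depend on $Y$. This idea comes from W.~Zhang's proof of the arithmetic fundamental lemma \cite{Z21}, where diagonal cycles are traded for special divisors and fixed points of Hecke operators. The generic fiber of the class is a zero-cycle whose degree is a Lefschetz number. This accounts for the sign and for the factor $\dim M$ in \eqref{eq:main}.

To obtain the Beilinson--Bloch height one has to add correction terms, and we show that these are $O(\deg Y)$. At the places in $N$ we use Jannsen's semisimplicity theorem (\S\ref{ss:bad}). At the archimedean places we use a uniform spectral gap (\S\ref{s:gap}). Finally we prove $\hgt Y/\deg Y\to\infty$ by cutting $Y$ with a Shimura curve, on which many of the intersection points collide modulo $p$ (\S\ref{s:north}).

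\subsection{More background}
The closest earlier work is that of S.~Zhang \cite{Zh}, who constructs the height pairing on the product of a curve and a surface and studies the height of the graph of a map between them. Gao and S.~Zhang \cite{GaZ} prove generic positivity and a Northcott property for Ceresa and Gross--Schoen cycles. Their cycles move in families, whereas ours are rigid. For unitary groups, the reciprocity laws of \cite{LTXZZ} and the $p$-adic height formula of \cite{DZ} give criteria for the non-vanishing of Abel--Jacobi images of diagonal cycles. They give no information on the real-valued height. For unitary Shimura varieties with smooth models, the modularity theorem of Qiu \cite{Qiu} gives precise information on $\hgt Y$. We are not aware of an earlier result on the non-vanishing or the sign of the heights of GGP cycles in arbitrarily high dimension.

\subsection{Notation}
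Shimura varieties and their models are Deligne--Mumford stacks. Locally on the base they are quotients of projective schemes by finite groups. As in \cite{RSZ}, we use arithmetic intersection theory \cite{GS90,GS92,BGS} for such stacks, cf.\ \cite{Gi}. All Chow groups are tensored with $\BR$ unless stated otherwise. For classes of complementary codimension, $y\cdot y'$ is the arithmetic degree of the product. We write $(y\,|\,Z)$ for the pairing of an arithmetic class with a proper cycle \cite[\S2.3]{BGS}. Products of models are taken over the ring of integers. Implied constants never depend on $Y$.

\section{The setting}\label{s:setting}

\subsection{The Shimura variety}
Let $F_0\neq\BQ$ be totally real and let $n\geq3$ be odd. We consider two cases.
\begin{itemize}
\item[(O)] $F=F_0$, and $V$ is a quadratic space of dimension $n+2$, of signature $(n,2)$ at one real place. We put $G=\SO(V)$.
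\item[(U)] $F/F_0$ is a CM extension, and $V$ is a hermitian space of dimension $n+1$, of signature $(n,1)$ at one real place. We put $G=\U(V)$.
\end{itemize}
In both cases $V$ is positive definite at the other real places, and $\fkq(x)\in F_0$ denotes the length of $x\in V$. We assume that $2$ and $3$ are unramified in $F$. For a finite place $v$ of $F_0$, let $q_v$ be the cardinality of the residue field.

Let $N$ be a finite set of places of $F_0$ whose residue characteristics are prime to $6\,\mathrm{disc}(F)$. In case (U) we require them to be inert. Let $\Lambda\subset V$ be an $O_F$-lattice. We call $e\in V_v$ \emph{standard} in the following situations.
\begin{itemize}
\item The place $v$ is unramified in $F/F_0$, and $\Lambda_v$ is the orthogonal sum of $O_{F,v}e$ and a self-dual lattice. The valuation of $\fkq(e)$ is $1$ if $v\in N$ and $0$ otherwise. In case (O), self-dual means that $\fkq$ is integral and $\fkq(x+y)-\fkq(x)-\fkq(y)$ is perfect.
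\item The place $v$ is ramified in $F/F_0$, we have $\Lambda_v=\varpi\Lambda_v^\vee$ for a uniformizer $\varpi$ of $F_v$, and $e\in\Lambda_v^\vee$ has unit length.
\end{itemize}
We assume that there is a standard vector at every finite place. Let $K_v$ be the parahoric stabilizer of $\Lambda_v$ and let $K=\prod K_v$. Let $X$ be the Shimura variety of $G$ of level $K$. It is smooth and proper of dimension $n$ over $F$. We denote by $L$ its Hodge bundle, which is ample, and put $\deg X=c_1(L)^n$.

By the reciprocity law, the Galois group of $F$ permutes the geometric components transitively. Hence $X$ is connected over $F$. The same holds at every level, and for the smaller groups below.

\subsection{The representation}
Fix distinct primes $p_1,p_2$ which are prime to $6N\,\mathrm{disc}(F)$. Let $\pi$ be an automorphic representation of $G$ which contributes to $H^*(X(\BC),\BC)$ and is tempered at the places above $p_1p_2$.

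Let $\BT$ be the real spherical Hecke algebra of $G$ at the primes not dividing $N\,\mathrm{disc}(F)$. It acts semisimply on the cohomology. Let $M$ be the sum of its eigenspaces for $\pi$ and $\ov\pi$, and fix $t\in\BT$ which acts as the projector onto $M$. Through an isomorphism $\BC\simeq\ov\BQ_2$ we also view $M$ as a Galois representation.

We use the following theorem of Yang and Zhu. An unramified parameter is \emph{generic} in their sense if its adjoint $L$-factor has no pole at $s=1$.

\begin{theorem}[\cite{YZ}]\label{thm:YZ}
Consider a proper Shimura variety of abelian type whose level is hyperspecial at a prime $p>2$. A generic eigensystem of the Hecke algebra at $p$ occurs in its cohomology with coefficients in $\ov\BQ_\ell$, $\ell\neq p$, only in the middle degree.
\end{theorem}

In particular $M\subset H^n(X)$, and the cohomology class of the correspondence $t$ lies in $M\otimes M$.

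\subsection{Special divisors}
Fix a finite set of primes containing the divisors of $6p_1p_2N\,\mathrm{disc}(F)$, and let $S$ be the set of places of $F_0$ above them. For $v\in S$ fix a standard vector $e_v$. In case (U), an inert place $v\notin S$ is \emph{supersingular for $\pi$} if some eigenvalue of the geometric Frobenius of $F_v$ on $M$ is $q_v^n$ times a root of unity.

Let $u\in V$ have totally positive length, let $H\subset G$ be its stabilizer, and put $K_H=K\cap H(\mathbb A_f)$. Let $Y$ be the Shimura variety of $H$ of level $K_H$. The natural map $\iota\colon Y\to X$ is finite and unramified.

\begin{definition}
The special divisor $Y$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item For $v\in S$ we have $F_vu=k_vF_ve_v$ for some $k_v\in K_v$.
\item For $v\notin S$, the length of a generator of $\Lambda_v\cap F_vu$ has valuation at most $1$. We denote by $R(Y)$ the set of $v\notin S$ where the valuation is $1$.
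\item In case (U), the places in $R(Y)$ are inert and not supersingular for $\pi$.
\end{enumerate}
\end{definition}

We regard the $k_v$ as part of the data. Limits over $Y$, and the phrase ``all but finitely many $Y$'', refer to the images $\iota(Y)\subset X$.

In case (O), Dirichlet's theorem provides infinitely many totally positive $\xi$ which are close to $\fkq(e_v)$ for $v\in S$ and generate a prime ideal outside $S$. By the Hasse principle and strong approximation, each of them is the length of an admissible $u$. In case (U), the same argument shows that the only constraint on $R(Y)$ besides (3) is the parity of its cardinality. This justifies the claims made after the table in the introduction.

\subsection{The cycles}
Let $H_0\subset\prod_{v\mid p_1p_2}G(F_{0,v})$ be the stabilizer of $(e_v)$. Conjugation by $(k_v)$ identifies it with the component of $H$ above $p_1p_2$. Let $K_0=H_0\cap\prod_{v\mid p_1p_2}K_v$; it is hyperspecial, and we give it volume one. Let $\CH=\CH_1\otimes\CH_2$ be the real Hecke algebra of $(H_0,K_0)$, where $\CH_i$ is the factor above $p_i$.

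Let $f_i\in\CH_i$ be the element with Satake transform
\[
\wh f_i(\sigma)=\prod_{v\mid p_i}L(1,\sigma_v,\mathrm{Ad})^{-1},
\]
and put $\CI=f_1f_2\CH$. We have $f_i^\vee=f_i$. By Theorem \ref{thm:YZ} and semisimplicity,
\begin{equation}\label{eq:kill}
f_i\,H^j(Y)=0\qquad(j\neq n-1,\ i=1,2).
\end{equation}

For $g\in H_0$ let $Y_g$ be the Shimura variety of level $K_H\cap gK_Hg^{-1}$, with its two finite \'etale maps $a_g,b_g\colon Y_g\to Y$. Define $X_g\to X\times X$ in the same way. There is a finite map $Y_g\to X_g$ over $\iota\times\iota$. Up to isomorphism over $X\times X$, the variety $X_g$ does not depend on $Y$.

An element $\varphi\in\CH$ acts through the correspondence $T_\varphi=\sum_g\varphi(g)[Y_g]$. Here and below, sums over $g$ run over $K_0\backslash H_0/K_0$. Since $\Delta_Y$ is the pull-back of the diagonal under $1\times\iota$, the cycle of the introduction is
\[
\gamma_Y(\varphi)=(1\times T_\varphi)(1\times\iota)^*[t].
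\]
By \eqref{eq:kill}, it is cohomologically trivial as soon as $\varphi$ is divisible by $f_1$ or by $f_2$.

\begin{lemma}\label{lem:alpha}
The quadratic form $\alpha_\pi$ of \eqref{eq:alpha} is positive definite on $\CH$.
\end{lemma}
\begin{proof}
Since $\pi$ is tempered above $p_1p_2$, the restriction of $\omega_\pi$ to $H_0$ is bounded by the Harish-Chandra function of $H_0$ times an exponentially decreasing function. This is the estimate behind the convergence of the local integrals $\int_{H_0}\omega_\pi\ov{\omega_\sigma}$ in \cite{II,Ha}. Thus the restriction is a non-zero, square-integrable, positive definite function. By the spherical Plancherel formula,
\[
\alpha_\pi(\varphi)=\int|\wh\varphi(\sigma)|^2\,m(\sigma)\,d\sigma
\]
for a non-zero function $m\geq0$ on the tempered spherical dual, given by these local integrals. A non-zero $\wh\varphi$ is a Laurent polynomial, so it vanishes only on a set of measure zero.
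\end{proof}

\section{Regular integral models}\label{s:models}

\subsection{The models}
Let $Y$ be admissible. We identify a non-split place of $F_0$ with the place of $F$ above it.

\begin{proposition}\label{prop:models}
There are regular, proper and flat models $\CX$ and $\CY$ over $O_F$, and an extension $\iota\colon\CY\to\CX$, with the following properties.
\begin{enumerate}
\item $\CX$ does not depend on $Y$ and is smooth outside $N$, and $\CY$ is smooth outside $R(Y)$.
\item Hecke correspondences at places above a prime $p$ extend to finite \'etale correspondences over $O_F[1/p]$.
\item For $v\in R(Y)$ the fiber $\CY_v$ has finitely many singular points. In case (O), $\CY$ is given \'etale locally at such a point by $x_1^2+\dots+x_n^2=\varpi$, with $\varpi$ a uniformizer. In case (U), blowing up such a point yields a special fiber with normal crossings. The exceptional divisor $\BP^{n-1}$ has multiplicity $q_v+1$ and meets the rest of the fiber in a Fermat hypersurface of degree $q_v+1$.
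\end{enumerate}
\end{proposition}
\begin{proof}
This is a compilation of known results. If $v\notin R(Y)$, the line $F_vu$ contains a standard vector. Hence $K_{H,v}$ is hyperspecial in $H(F_{0,v})$, except if $v$ ramifies in $F$. In that case it is the parahoric stabilizer of an almost $\varpi$-modular lattice \cite[\S4.1, \S9.7]{LRZ}. If $v\in R(Y)$, the lattice $\Lambda_v\cap u^\perp$ is almost self-dual, and $K_{H,v}$ consists of the elements which stabilize it and act trivially on its discriminant group. In case (O) this group is parahoric.

At a prime $p$ where the level is parahoric we take the canonical models. For $p\leq3$ the levels are hyperspecial, and the models are smooth and functorial \cite{Ki,KM}. For $p>3$ they are \'etale locally isomorphic to their local models \cite{KPZ} and functorial \cite{DY}. They satisfy (2), they are proper \cite{Ma}, and they glue over $O_F$, cf.\ \cite{Lo}.

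The local model at a place above $v$ depends only on the group over $F_{0,v}$, since the Hodge cocharacter is trivial at all but one embedding. It is smooth in the hyperspecial case and, by exotic smoothness, in the two ramified unitary cases \cite[\S5.3]{LRZ}. For an almost self-dual lattice it is semi-stable in case (U). In case (O) it is the quadric of isotropic lines, which is regular and has one non-smooth point, of the stated form \cite[\S12.7]{HPR}.

There remains case (U) at the primes below $R(Y)$, where $\CX$ is smooth. We let $\CY$ be the normalization of $\CX$ in $Y$. Then (2) is inherited from $\CX$. On the finite \'etale cover of $\CX$ given by the moduli space of \cite{RSZ}, $\CY$ becomes a union of connected components of a Kudla--Rapoport divisor, for a length of valuation at most one. Such a divisor is smooth when the valuation is zero. When the valuation is one, it is regular \cite{Ter} and has the structure described in (3), see \cite{LiRZ} and \cite[\S5.2]{LTXZZ}.
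\end{proof}

Since $N$ and $R(Y)$ are disjoint, $\CW=\CX\times\CY$ is regular. Let $\CX^\circ\subset\CX$ be the smooth locus over $O_F$. Then
\begin{equation}\label{eq:smooth}
\iota(\CY)\subset\CX^\circ .
\end{equation}
Indeed, for $v\in N$ every closed point of $\CY_v$ lies on a section over the strict henselization, and a section of a regular model lies in its smooth locus.

\begin{lemma}\label{lem:sp}
Let $v\in R(Y)$, and let $\Phi_v$ be the kernel of the specialization map from $H^n(\CY_{\bar v},\ov\BQ_2)$ to $H^n(Y_{\ov F},\ov\BQ_2)$. Then $(M\otimes\Phi_v)(n)$ has no non-zero Frobenius invariants.
\end{lemma}
\begin{proof}
The space $\Phi_v$ is a quotient of the sum of the spaces of vanishing cycles at the singular points, and inertia acts trivially on it.

In case (O) the relative dimension $n-1$ is even. By \cite[Exp.~XV]{SGA7}, inertia acts on each space of vanishing cycles through the character of $F_v(\sqrt\varpi)$, which is non-trivial. Hence $\Phi_v=0$.

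In case (U) we compute the nearby cycles on the blow-up, where they are tame. Their cohomology over $\BP^{n-1}$ is built from Tate twists of the cohomology of the projective and affine Fermat hypersurfaces of degree $q_v+1$. These varieties are supersingular. So the Frobenius eigenvalues on $\Phi_v$ are powers of $q_v$ times roots of unity. The eigenvalues on $M$ have absolute value $q_v^n$, and $v$ is not supersingular for $\pi$.
\end{proof}

\subsection{Heights}
An \emph{extension} of $\gamma\in\Ch^n(X\times Y)$ is a class $y\in\hCh^n(\CW)$ with generic fiber $\gamma$. Two extensions differ by a sum of vertical cycles and a class $a(\eta)$, with $\eta$ a smooth form. The extension $y$ is \emph{flat} if its curvature $\omega(y)$ vanishes and $y$ is orthogonal to all vertical cycles. Following Beilinson \cite{Be} and Bloch \cite{Bl}, the height of $\gamma$ is \emph{defined} if a flat extension $y$ exists. In that case
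\[
\langle\gamma,\gamma\rangle=y\cdot y=y\cdot y'
\]
for every extension $y'$ of $\gamma$. In particular it does not depend on $y$.

Fix a hermitian line bundle $\ov\CL$ on $\CX$ extending $L$, and put
\[
\deg Y=c_1(\iota^*L)^{n-1},\qquad \hgt Y=\big(\wh c_1(\ov\CL)^n\,|\,\iota_*\CY\big).
\]

\section{Intersection numbers}\label{s:int}

\subsection{An extension of the cycle}
The stack $\CX\times\CX^\circ$ is regular. Fix an extension $\wh t\in\hCh^n(\CX\times\CX^\circ)$ of $[t]$ with harmonic curvature. By \eqref{eq:smooth} we may put
\[
x=(1\times\iota)^*\wh t\in\hCh^n(\CW).
\]
Let $\CY_g$ be the normalization of $\CY\times\CY$ in $Y_g$, with its proper maps $a_g,b_g$ to $\CY$. Using the cap product of \cite[\S2.2]{GS92}, we let $\varphi\in\CH$ act on $\hCh^n(\CW)$ by
\[
[\varphi]\,y=\sum_g\varphi(g)\,(1\times b_g)_*\big((1\times a_g)^*y\cap[\CX\times\CY_g]\big).
\]
Then $y_\varphi=[\varphi]x$ is an extension of $\gamma_Y(\varphi)$. These operators need not be multiplicative in $\varphi$, but they have the following properties.
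\begin{itemize}
\item[(a)] The adjoint of $[\varphi]$ is $[\varphi^\vee]$. This is the projection formula.
\item[(b)] For $\varphi,\varphi'\in\CH_i$, the image of $[\varphi][\varphi']-[\varphi\varphi']$ consists of vertical cycles above $p_i$. Indeed, over $O_F[1/p_i]$ we are composing finite \'etale correspondences.
\item[(c)] For $\varphi_i\in\CH_i$ we have $[\varphi_1][\varphi_2]=[\varphi_2][\varphi_1]=[\varphi_1\varphi_2]$. This holds for cycles with supports, where it can be checked one prime at a time. At each prime one of the two correspondences is finite \'etale, so flat base change applies.
\end{itemize}

\begin{lemma}\label{lem:vert}
If $\varphi$ is divisible by $f_1$ or by $f_2$, then $y_\varphi$ is orthogonal to all vertical cycles above places outside $N$.
\end{lemma}
\begin{proof}
It suffices to show that the $\ell$-adic class of $y_\varphi$ on the geometric fiber $\CW_{\bar v}$ vanishes, for one $\ell$ prime to $v$. Its specialization to the generic fiber vanishes. This settles the places where $\CW$ is smooth. If $v\in R(Y)$, then $\CX$ is smooth at $v$, and the class is obtained by applying $1\otimes T_\varphi\iota^*$ to the class of $t$. Hence it lies in $(M\otimes\Phi_v)(n)$. It is Frobenius invariant, so it vanishes by Lemma \ref{lem:sp}.
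\end{proof}

\subsection{The self-intersection}
Using the regular stack $\CX\times\CX^\circ\times\CX^\circ$, we define
\[
\wh\tau=\pr_{23,*}\big(\pr_{12}^*\wh t\cdot\pr_{13}^*\wh t\,\big)\in\hCh^n(\CX^\circ\times\CX^\circ).
\]
This class does not depend on $Y$. Its generic fiber $\tau$ is the composite of $t$ and its transpose, so $\tau$ acts on cohomology as the projector onto $M$. We view $\CY_g$ as a proper cycle on $\CX^\circ\times\CX^\circ$, by push-forward.

\begin{proposition}\label{prop:self}
For $\varphi,\varphi'\in\CI$,
\[
y_\varphi\cdot y_{\varphi'}=\sum_g(\varphi^\vee*\varphi')(g)\,(\wh\tau\,|\,\CY_g).
\]
\end{proposition}
\begin{proof}
By bilinearity we may assume $\varphi=\varphi_1\varphi_2$ and $\varphi'=\varphi_1'\varphi_2'$ with $\varphi_i,\varphi_i'\in f_i\CH_i$. Put $\psi_i=\varphi_i^\vee\varphi_i'$. By Lemma \ref{lem:vert}, both $[\varphi_2]x$ and $[\psi_1^\vee]x$ are orthogonal to the error terms in (b). This is the reason for using two auxiliary primes. Together with (a) and (c), it gives
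\begin{align*}
y_\varphi\cdot y_{\varphi'}
&=[\varphi_2]x\cdot[\varphi_1^\vee][\varphi_1'][\varphi_2']x
=[\varphi_2]x\cdot[\psi_1][\varphi_2']x\\
&=[\psi_1^\vee]x\cdot[\varphi_2^\vee][\varphi_2']x
=[\psi_1^\vee]x\cdot[\psi_2]x=x\cdot[\psi_1\psi_2]x .
\end{align*}
The contribution of $g$ to the last expression is $(\psi_1\psi_2)(g)$ times
\[
\big(\pr_{12}^*\wh t\cdot\pr_{13}^*\wh t\ \big|\ \CX\times\CY_g\big).
\]
The cycle $\CX\times\CY_g$ is the flat pull-back of $\CY_g$ under $\pr_{23}$. So this number equals $(\wh\tau\,|\,\CY_g)$ by the projection formula \cite[Prop.~2.3.1]{BGS}.
\end{proof}

\subsection{The places of bad reduction}\label{ss:bad}
Let $v\in N$, and let $\kappa$ be the residue field of $F_v$. The vertical correction needed at $v$ is the solution of a linear system which depends on $Y$. We show that its contribution is nevertheless given by a fixed class.

\begin{proposition}\label{prop:bad}
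There is a vertical class $\theta_v\in\hCh^n(\CX^\circ\times\CX^\circ)$, independent of $Y$, with the following property. Let $\varphi\in\CH$, and let $Z$ be a vertical cycle above $v$ such that $y_\varphi-Z$ is orthogonal to all vertical cycles above $v$. Then
\[
Z\cdot y_\varphi=\sum_g(\varphi^\vee*\varphi)(g)\,(\theta_v\,|\,\CY_g).
\]
\end{proposition}
\begin{proof}
By \cite{dJ} there is a smooth projective $\kappa$-scheme $P$ of pure dimension $n$ with a map $j\colon P\to\CX$ onto the fiber $\CX_v$. The map $j$ is a local complete intersection morphism, because both sides are regular. Hence the refined pull-back $j^![P]$ is a cycle class on $P\times_\CX P$. Its image on $P\times P$ is a correspondence $A\in\Ch^{n+1}(P\times P)$.

Since $\CY$ is smooth at $v$, the map $J=j\times1\colon P\times\CY_v\to\CW$ is a smooth base change of $j$. Refined pull-back commutes with proper push-forward, flat pull-back and Chern classes \cite[Ch.~6, Ch.~20]{Fu}. Moreover, the Chow ring of $P\times\CY_v$ is generated by Chern classes. Therefore
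\[
J^*J_*=A\times1\quad\text{on }\Ch^*(P\times\CY_v).
\]
In particular $A\times1$ is symmetric for the intersection pairing $(\ ,\ )$ on $P\times\CY_v$.

The category of motives over $\kappa$ modulo numerical equivalence is abelian and semisimple \cite{Ja}. In such a category every morphism has a generalized inverse. So there is $A^+\in\Ch^{n-1}(P\times P)$ such that $AA^+A$ is numerically equivalent to $A$. We write $A$ and $A^+$ also for $A\times1$ and $A^+\times1$.

Write $Z=J_*w$ and put $z=J^*y_\varphi$. The hypothesis says that $z$ is numerically equivalent to $Aw$. Hence
\[
\frac{Z\cdot y_\varphi}{\log\#\kappa}=(w,z)=(w,Aw)=(Aw,A^+Aw)=(z,A^+z).
\]
Now $z=(1\times T_\varphi)(1\times\iota)^*t_v$, where $t_v=(j\times1)^*\wh t\in\Ch^n(P\times\CX_v^\circ)$. Since $P$ is proper, the composite
\[
\Theta_v={}^{\mathrm t}t_v\circ A^+\circ t_v\in\Ch^{n-1}(\CX^\circ_v\times\CX^\circ_v)
\]
is defined. The Hecke correspondences are finite \'etale at $v$, so
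\[
(z,A^+z)=\sum_g(\varphi^\vee*\varphi)(g)\deg\big(\Theta_v\cap[\CY_{g,v}]\big).
\]
We take for $\theta_v$ the push-forward of $\Theta_v$ to $\CX^\circ\times\CX^\circ$.
\end{proof}

\subsection{The archimedean places}
For each complex embedding of $F$, the conjugate of $Y\to X$ is again a special divisor on a Shimura variety of the same kind \cite{Mi}. We use the K\"ahler metrics defined by the Hodge bundle. Then $\iota$ is an isometric immersion, and the volume of $Y$ is proportional to $\deg Y$. The following statement is proved in \S\ref{s:gap}.

\begin{proposition}\label{prop:gap}
There is $\lambda>0$ such that, for every $Y$ and every complex embedding of $F$, the non-zero eigenvalues of the Laplacian on $n$-forms on $Y(\BC)$ are at least $\lambda$.
\end{proposition}

\begin{lemma}\label{lem:arch}
Let $\varphi\in\CI$. Then $\omega(y_\varphi)=dd^c\eta$ for some smooth form $\eta$. The number $c_\infty(\varphi)=a(\eta)\cdot y_\varphi$ does not depend on $\eta$, is quadratic in $\varphi$, and is $O(\deg Y)$.
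\end{lemma}
\begin{proof}
Fix a complex embedding. We have $\omega(\wh t\,)=\sum_k\mu_k\boxtimes\nu_k$, a finite sum with fixed harmonic $n$-forms $\mu_k,\nu_k$ of pure type. Thus $\omega(y_\varphi)=\sum_k\mu_k\boxtimes\beta_k$ with $\beta_k=T_\varphi\iota^*\nu_k$. The forms $\beta_k$ are bounded pointwise, so $\|\beta_k\|_2^2\ll\deg Y$. They are exact by \eqref{eq:kill}.

By the K\"ahler identities, $\beta_k=dd^c\eta_k$, where $\eta_k$ is a constant multiple of $\bar\partial^*\partial^*\Box^{-2}\beta_k$ and $\Box$ is the Laplacian. Hence $\|\eta_k\|_2\ll\lambda^{-1}\|\beta_k\|_2$. With $\eta=\sum_k\mu_k\boxtimes\eta_k$, the Cauchy--Schwarz inequality gives
\[
a(\eta)\cdot y_\varphi=\tfrac12\int\eta\wedge\omega(y_\varphi)\ll\deg Y .
\]
The independence of $\eta$ follows from Stokes' theorem, and our $\eta$ is linear in $\varphi$.
\end{proof}

\subsection{The height formula}
Put $\wh\tau'=\wh\tau-\sum_{v\in N}\theta_v$, and define a quadratic form on $\CI$ by
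\begin{equation}\label{eq:B}
B_Y(\varphi)=\sum_g(\varphi^\vee*\varphi)(g)\,(\wh\tau'\,|\,\CY_g)-c_\infty(\varphi).
\end{equation}

\begin{theorem}\label{thm:formula}
Let $\varphi\in\CI$. If the height of $\gamma_Y(\varphi)$ is defined, it equals $B_Y(\varphi)$. It is defined if $N=\emptyset$.
\end{theorem}
\begin{proof}
A flat extension has the form $y=y_\varphi-\sum_vZ_v-a(\eta)$, with $Z_v$ vertical above $v$ and $dd^c\eta=\omega(y_\varphi)$. The height is $y\cdot y_\varphi$. By Lemma \ref{lem:vert}, the $Z_v$ with $v\notin N$ do not contribute. The other terms are given by Propositions \ref{prop:self} and \ref{prop:bad} and Lemma \ref{lem:arch}. If $N=\emptyset$, then $y_\varphi-a(\eta)$ is flat by Lemmas \ref{lem:vert} and \ref{lem:arch}.
\end{proof}

\begin{remark}\label{rem:flat}
For $v\in N$, the class of $y_\varphi$ on $\CW_{\bar v}$ lies in $H^{n+1}(\CX_{\bar v})\otimes H^{n-1}(\CY_{\bar v})$, by \eqref{eq:kill}. Suppose that the eigensystems of $\pi$ and $\ov\pi$ do not occur in $H^{n+1}(\CX_{\bar v})$ for any $v\in N$. Then we may choose $t$ to be the product of two projectors onto $M$, the first of which kills these spaces. For this choice all the heights are defined.
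\end{remark}

\section{Proof of Proposition \ref{prop:gap}}\label{s:gap}

We follow the approach of Bergeron and Clozel \cite{BC13,BC17}, who treat real, complex and quaternionic hyperbolic manifolds.

\subsection{The automorphic input}
Put $m=n+1$ in case (O) and $m=n$ in case (U). Let $\sigma$ be a discrete automorphic representation of $H$, or of one of the conjugate groups. We use two facts.

First, there are unitary cuspidal representations $\Pi_i$ of general linear groups over $F$ and integers $d_i\geq1$ with the following property. The isobaric sum of the $\Pi_i|\cdot|^{(d_i-1)/2-k}$, $0\leq k<d_i$, is a representation of $\GL_m$ whose infinitesimal character and almost all of whose Satake parameters are those of $\sigma$, under the standard embedding. This is Arthur's weak transfer, in the form given by Shin \cite[\S2.5]{Sh}. It depends on the weighted fundamental lemma, whose remaining cases are proved in \cite{HD}. By strong multiplicity one, the family $(\Pi_i,d_i)$ is self-dual in case (O) and conjugate self-dual in case (U). In case (O) the central character of the sum is the discriminant character of $u^\perp$.

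Second, an archimedean component of $\Pi_i$ is induced from representations $\delta|\cdot|^s$ with
\begin{equation}\label{eq:LRS}
|\mathrm{Re}\,s|\leq\tfrac12-\tfrac1{m^2+1},
\end{equation}
see \cite{LRS,MSp}. At a real place, $\delta$ is $1$, $\sgn$, or a discrete series $D_a$ of $\GL_2$ with infinitesimal character $\pm a/2$. At a complex place, $\delta=(z/|z|)^a$.

So the infinitesimal character of $\sigma$ at the non-compact place is a union of blocks indexed by triples $(\delta,s,d)$. The entries of a block lie in $s+\frac12\BZ$, and the family of triples is stable under $s\mapsto-s$.

\subsection{The proof}
Suppose the proposition is false. By Kuga's lemma there is a sequence of such $\sigma$ whose components at the non-compact place contain a fixed $K_\infty$-type of $\bigwedge^n\mathfrak p$, and whose Casimir eigenvalues are non-zero and tend to $0$. Let $\rho$ be the infinitesimal character of the trivial representation.

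The infinitesimal characters tend to $\rho$ along a subsequence. Indeed, by elliptic estimates, the matrix coefficients of unit vectors of the given type have uniformly bounded derivatives of every order. A subsequence converges to a positive definite function. This function generates a unitary representation which contains the type, is killed by the Casimir operator, and has the limiting infinitesimal character. Its relative Lie algebra cohomology in degree $n$ is non-zero \cite[II.2.3]{BW}. So the limit is $\rho$, by Wigner's lemma.

The entries of $\rho$ lie in $\frac12\BZ$. By \eqref{eq:LRS}, all the $s$ therefore tend to $0$. Take $\sigma$ far out in the sequence, so that replacing every $s$ by $0$ gives $\rho$. Some $s$ is non-zero, since the Casimir eigenvalue is non-zero. The two distinct blocks $(\delta,\pm s,d)$ then produce repeated entries of $\rho$.

In case (U) the entries of $\rho$ are distinct, a contradiction.

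In case (O) write $m=2k$. The entries of $\rho$ are $\pm1,\dots,\pm(k-1),0,0$. So the two blocks are $\sgn^\epsilon|\cdot|^{\pm s}$, and the product of their determinants is trivial. The other blocks have non-zero integral entries. They are therefore of the form $(D_a,0,d)$ with $a+d$ odd. Such a block has size $2d$ and determinant $\sgn^{(a+1)d}=\sgn^d$. Hence the central character is $\sgn^{k-1}$ at our place. But the discriminant character of a space of signature $(2k-2,2)$ is $\sgn^k$. This contradiction completes the proof. \qed

\section{Pairing a fixed class with a moving divisor}\label{s:moving}

\subsection{A lower bound}
We use the following standard fact, cf.\ \cite[Thm.~1.4]{FL}. On a polarized projective variety, every curve $\Gamma$ satisfies
\begin{equation}\label{eq:curve}
|\Gamma\cdot D|\ll\deg D\quad\text{for all effective Cartier divisors }D.
\end{equation}

Let $\CV$ be an integral regular scheme, projective and flat over $\BZ$, of relative dimension $n$. For a divisor $D$ on its generic fiber, let $\ov D$ be the closure in $\CV$.

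\begin{lemma}\label{lem:lower}
Let $\wh z\in\hCh^n(\CV)_\BQ$, with generic fiber a zero-cycle $z$. Let $D$ run through the effective divisors on the generic fiber.
\begin{enumerate}
\item If $z=0$, then $(\wh z\,|\,\ov D)=O(\deg D)$.
\item If $\deg z>0$, then $(\wh z\,|\,\ov D)\geq-C\deg D$ for a constant $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The class $\wh z$ is a combination of vertical curves and a class $a(\eta)$. The integral of $\eta$ over $D$ is $O(\deg D)$. The divisor $\ov D$ restricts to an effective Cartier divisor of degree $O(\deg D)$ on each component of a closed fiber. So \eqref{eq:curve} applies to the vertical curves.

(2) We may replace $\CV$ by a regular alteration and pull back $\wh z$ and $D$. This multiplies $(\wh z\,|\,\ov D)$ by the degree of the alteration, and the new degree of $D$ is $O(\deg D)$ by \eqref{eq:curve}.

After extending the ground field, write $z=\sum m_iP_i$ with rational points $P_i$. Choose $n$ hypersurface sections of the same degree which meet transversally in a finite set containing the $P_i$. Blowing up this set gives a morphism to $\BP^{n-1}$, of which the exceptional divisors $E_i$ are sections. Let $\xi$ be the pull-back of the hyperplane class and let $E=\sum m_iE_i$. Then the pull-back of $z$ is $E\cdot\xi^{n-1}$. By \cite{dJ} we may therefore assume that $\CV$ maps to $\BP^{n-1}_\BZ$ and that $z=E\cdot\xi^{n-1}$.

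The divisor $E$ has positive degree on the generic fiber of the map to $\BP^{n-1}$, which is a curve. Hence $E+c\xi$ is $\BQ$-linearly equivalent to an effective divisor $E'$ for large $c$. Since $\xi^n=0$, we have $z=E'\cdot\xi^{n-1}$. Let $\wh E'$ be the closure of $E'$ with a non-negative Green function, and let $\wh\xi$ carry the Fubini--Study metric. By (1) we may replace $\wh z$ by $\wh E'\cdot\wh\xi^{\,n-1}$.

Fubini--Study heights of effective cycles are non-negative \cite[\S3.2]{BGS}. So $(\wh E'\cdot\wh\xi^{\,n-1}\,|\,\ov D)\geq0$ for every prime divisor $D$ not contained in $E'$. The finitely many other prime divisors are absorbed in $C$.
\end{proof}

\subsection{Application to the Hecke correspondences}

\begin{proposition}\label{prop:asym}
Let $g\in H_0$, and suppose that $\hgt Y/\deg Y\to\infty$. Then
\[
\frac{(\wh\tau'\,|\,\CY_g)}{\hgt Y}\longrightarrow-\frac{\dim M}{\deg X}\,\mathrm{vol}(K_0gK_0)\,\mathrm{Re}\,\omega_\pi(g).
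\]
\end{proposition}
\begin{proof}
Recall that $X_g$ is connected. Choose $\CV$ as above which is an alteration, of degree $r$ say, of the normalization of $\CX\times\CX$ in $X_g$. Pull $\wh\tau'$ back to the preimage of $\CX^\circ\times\CX^\circ$, and extend it to a class $\wh z$ on $\CV$. Let $\wh\ell$ be the pull-back of $\wh c_1(\ov\CL)$ under the first projection. These data do not depend on $Y$.

Let $D$ be the pull-back of the divisor on $X_g$ defined by $Y_g$. By \eqref{eq:smooth}, $\ov D$ lies over $\CX^\circ\times\CX^\circ$. The projection formula gives
\[
(\wh z\,|\,\ov D)=r\,(\wh\tau'\,|\,\CY_g),\qquad
(\wh\ell^{\,n}\,|\,\ov D)=r\,\mathrm{vol}(K_0gK_0)\hgt Y,
\]
and $\deg D\ll\deg Y$. We claim that
\[
\frac{(\wh z\,|\,\ov D)}{(\wh\ell^{\,n}\,|\,\ov D)}\longrightarrow\frac{\deg z}{\deg\ell^n}.
\]
By linearity it suffices to prove this for an arbitrary class $\wh z$ with rational coefficients. For such a class, apply Lemma \ref{lem:lower}(2) to $\wh z-c\,\wh\ell^{\,n}$ and to $c'\wh\ell^{\,n}-\wh z$, where $c<\deg z/\deg\ell^n<c'$ are rational.

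It remains to compute the degrees. Let $e$ be the degree of $X_g$ over $X$. Then $\deg\ell^n=re\deg X$. The number $\deg z/r$ is the intersection number of the correspondences $\tau$ and $X_g$. By the Lefschetz formula it is $(-1)^n$ times the trace of $[KgK]$ on $M$. This trace is $e\dim M\cdot\mathrm{Re}\,\omega_\pi(g)$, and $n$ is odd.
\end{proof}

\section{Heights of special divisors}\label{s:north}

\subsection{The statement}
\begin{theorem}\label{thm:north}
As $Y$ runs through the admissible special divisors, $\hgt Y/\deg Y\to+\infty$.
\end{theorem}

Fix a cover of $X$ of neat level. Let $X_0=\Gamma\backslash\BD$ be its neutral component, viewed over $\ov\BQ$, and let $Y_0$ be the pull-back of the divisor $\iota_*Y$ to $X_0$. The geometric components of the cover are conjugate over $F$. So it suffices to show that the height of $Y_0$, divided by its degree, tends to infinity. The choice of model and metric changes this quotient by $O(1)$.

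The \emph{branches} of $Y_0$ on $\BD$ are hyperplane sections $\BD_{u'}=\{z\perp u'\}$ with $u'\in V$. Each irreducible component of $Y_0$ determines $\iota(Y)$, because $Y$ is connected over $F$. We use the following consequence of Ratner's theorem \cite{MSh}, cf.\ \cite{KoM}.

\smallskip
\noindent(E) \emph{On a fixed congruence quotient of $\BD$, the currents of integration over distinct irreducible special divisors, divided by their degrees, converge to a multiple of the curvature form of $L$.}
\smallskip

A point of multiplicity $\mu$ on a divisor forces mass $\gg\mu r^{2n-2}$ in the ball of small radius $r$ around it. The limit in (E) has mass $O(r^{2n})$ there. Hence
\begin{equation}\label{eq:mult}
\max_P\ \mathrm{mult}_P\,Y_0=o(\deg Y_0).
\end{equation}

\subsection{Cutting with a Shimura curve}
Fix a subspace $V_1\subset V$ whose signature at the distinguished place is $(1,2)$ in case (O) and $(1,1)$ in case (U). It defines a disc $\BD_1\subset\BD$ and a quaternionic Shimura curve $C=\Gamma_1\backslash\BD_1\to X_0$.

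A branch either contains $\BD_1$, or meets it transversally in at most one point, which is a CM point. The branches of the second kind cut out an effective divisor $D$ on $C$. We regard $D$ as a family of $d$ points, each labelled by a branch. The normal bundle of a branch is $L^{-1}$. So by \eqref{eq:mult}, the branches of the first kind contribute $o(\deg Y_0)$ to $Y_0\cdot C$. By (E) we obtain
\begin{equation}\label{eq:d}
d=(c+o(1))\deg Y_0,\qquad c>0 .
\end{equation}

Let $v$ be a place of $F_0$ outside a large finite set which depends only on $C\to X_0$. In case (U) assume $v$ inert. For a point of $D$, normalize the vector $u'$ of its branch to be primitive in $\Lambda_v$. Call the point \emph{$v$-good} if the projection $u_1$ of $u'$ to $V_1$ has unit length and the orthogonal complement of $u_1$ in $V_1\cap\Lambda_v$ is anisotropic modulo $v$.

\begin{lemma}\label{lem:good}
For fixed $v$ and all but finitely many $Y$, at least $d/4$ points of $D$ are $v$-good.
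\end{lemma}
\begin{proof}
Being $v$-good depends only on the line $\ell$ spanned by $u'$ modulo $v$. On the principal congruence cover of level $v$, the pull-back of $Y_0$ decomposes as $\sum_\ell Y_\ell$. The pull-back of $D$ to a connected cover of $C$ decomposes accordingly as $\sum_\ell D_\ell$. The proof of \eqref{eq:d} gives $\deg D_\ell=(c_v+o(1))\deg Y_\ell$, with $c_v$ independent of $\ell$.

The number $\deg Y_\ell$ is constant on $\Gamma$-orbits of lines. By strong approximation, the orbit of $\ell$ is determined by the length of a generator, up to squares in case (O) and up to norms in case (U). So it suffices to count vectors of a given length modulo $v$. The complement of $V_1$ has dimension $n-1\geq2$. Hence the length of $u_1$ is uniformly distributed among such vectors, up to a total error $O(1/q_v)$. The good lines therefore form a proportion $\frac12+O(1/q_v)$ of each orbit in case (O), and $1+O(1/q_v)$ in case (U).
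\end{proof}

\begin{lemma}\label{lem:energy}
The average height of the points of $D$ tends to infinity. This remains true after removing the points which lie in a fixed finite subset of $C$.
\end{lemma}
\begin{proof}
We use a discriminant argument in the style of Bombieri and Zannier \cite{BZ}. By \eqref{eq:mult}, only $o(d)$ points are removed.

The torus fixing a $v$-good point is unramified and anisotropic at $v$, and its $v$-adic points lie in $K_v$. By the theory of complex multiplication, the point is defined over a field unramified above $v$, and has supersingular reduction at all places above $v$. By the mass formula, the reduction of $C$ has $O(q_v)$ supersingular points, with a constant independent of $v$. For these facts see \cite[\S11]{Ca} and \cite[\S3]{CV}.

Fix a non-constant map $\phi\colon C\to\BP^1$ over $\ov\BQ$. We enlarge the excluded set of places so that, above $v$, the map $\phi$ is defined over an unramified field and extends to the smooth model of $C$. For $a\neq b$ in $\BP^1(\ov\BQ)$, the product formula reads
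\[
h(a)+h(b)=\sum_w-\log\mathrm{dist}_w(a,b).
\]
Here $h$ is the Fubini--Study height, $\mathrm{dist}_w\leq1$ is the chordal distance, and the places $w$ carry their usual weights. We sum this identity over the ordered pairs $(P,Q)$ of points of $D$ with $\phi(P)\neq\phi(Q)$.

Let $w$ lie above $v$, of residue characteristic $p$. By Lemma \ref{lem:good} and the Cauchy--Schwarz inequality, at least $c'd^2/q_v$ pairs of $v$-good points have the same reduction at $w$, where $c'>0$ does not depend on $v$. By \eqref{eq:mult}, only $o(d^2)$ pairs have $\phi(P)=\phi(Q)$. Each of the remaining pairs satisfies $-\log\mathrm{dist}_w\geq\log p$, because the points are unramified. So for every finite set $\Sigma$ of places $v$ as above,
\[
\liminf_Y\ \frac2d\sum_{P\in D}h(\phi(P))\geq\frac{c'}{[F_0:\BQ]}\sum_{v\in\Sigma}\frac{\log q_v}{q_v}.
\]
The allowed places have positive density, so the right side is unbounded as $\Sigma$ grows.
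\end{proof}

\subsection{Proof of Theorem \ref{thm:north}}
We cannot apply B\'ezout's theorem directly, since $Y_0$ may contain the image of $C$. We pass to a derivative instead.

Fix a finite map $\kappa\colon X_0\to\BP^n$, given by a power of $L$, which is \'etale at the generic point of the image of $C$. Let $s$ be a homogeneous equation of the hypersurface $\kappa_*Y_0$. Its degree is $O(\deg Y_0)$. The height $h(s)$ of its vector of coefficients equals a positive constant times the height of $Y_0$, up to $O(\deg Y_0)$, cf.\ \cite[\S3.3, \S4]{BGS}.

Let $\mu$ be the order of vanishing of $s$ along $\kappa(C)$. Choose a divided derivative $s'=\partial^\alpha s/\alpha!$ of order $\mu$ which does not vanish identically on $\kappa(C)$. Binomial coefficients grow at most exponentially in the degree, so $h(s')\leq h(s)+O(\deg Y_0)$.

Let $P\in C$ be a point at whose image $\kappa$ is \'etale. Locally in the analytic topology we have $s=s_1s_2$, where $s_1$ is the product of the equations of the branches counted in $D$ at $P$. The factor $s_2$ vanishes to order $\mu$ along the curve. By the Leibniz rule, the restriction of $s'$ to $C$ is divisible at $P$ by the restriction of $s_1$.

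Thus the divisor of $s'$ on $C$ contains the divisor $D'$ obtained from $D$ by removing the finitely many points where $\kappa$ is not \'etale. The arithmetic B\'ezout theorem on the fixed curve $C$ gives
\[
\sum_{P\in D'}h(\kappa(P))\ll h(s')+\deg s'\ll h(s)+\deg Y_0 .
\]
By Lemma \ref{lem:energy} and \eqref{eq:d}, the left side divided by $\deg Y_0$ tends to infinity. Hence so does $h(s)/\deg Y_0$. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

By Theorem \ref{thm:north} we have $\hgt Y/\deg Y\to\infty$. Fix $\varphi\in\CI$. By Lemma \ref{lem:arch}, $c_\infty(\varphi)=o(\hgt Y)$. We apply Proposition \ref{prop:asym} to each of the finitely many terms in \eqref{eq:B} and obtain
\[
\lim_Y\frac{B_Y(\varphi)}{\hgt Y}
=-\frac{\dim M}{\deg X}\int_{H_0}(\varphi^\vee*\varphi)(g)\,\mathrm{Re}\,\omega_\pi(g)\,dg
=-\frac{\dim M}{\deg X}\,\alpha_\pi(\varphi).
\]
Together with Lemma \ref{lem:alpha} and Theorem \ref{thm:formula}, this proves Theorem \ref{thm:main}.

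On the finite-dimensional space $\CI_0$, the quadratic forms $B_Y/\hgt Y$ converge to a negative definite form. Hence $B_Y$ is negative definite on $\CI_0$ for all but finitely many $Y$. For such $Y$, suppose that $\gamma_Y(\varphi)=0$ with $\varphi\in\CI_0$. Then $0$ is a flat extension, so $B_Y(\varphi)=0$ by Theorem \ref{thm:formula}, and therefore $\varphi=0$. If $N=\emptyset$, the same theorem identifies $B_Y$ with the height. This proves Corollary \ref{cor:main}. \qed

\end{document}
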